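\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rems}[subsection]{Remarks}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\into}{\hookrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\spec}{Spec}

\begin{document}
\title[Mordell--Weil groups in pro-$p$ towers]{Mordell--Weil groups over maximal pro-$p$ extensions of complex function fields}
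\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a complex curve, and let $K_S(p)$ be its maximal pro-$p$ extension unramified outside a finite set $S$. We prove that for all but finitely many $p$, a non-isotrivial elliptic curve over $K$ acquires no new points over $K_S(p)$. The same holds for abelian varieties with a place of potentially toric reduction. For these primes, this answers Ellenberg's question on ranks in pro-$p$ towers, with no hypothesis on Galois images and without assuming that the tower is $p$-adic analytic. We deduce similar statements for torsors and curves, and we show that $K_S(p)$ is not a large field for almost all $p$.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the growth of Mordell--Weil groups in non-abelian towers of curves in characteristic zero, and its consequences for rational points over infinite extensions of function fields.

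Let $k$ be an algebraically closed field of characteristic zero, let $C$ be a smooth, projective, connected curve over $k$, and put $K=k(C)$. Fix a finite set $S\subset C(k)$. For a prime $p$, write $K_S(p)$ for the compositum of all Galois extensions of $K$ of $p$-power degree that are unramified outside $S$. If $S$ is not empty, the Galois group of $K_S(p)/K$ is a free pro-$p$ group of rank $2g(C)+|S|-1$. Our first result is that, for most $p$, an elliptic curve gains no points anywhere in this tower.

\begin{thm}\label{thm:elliptic}
Let $E$ be an elliptic curve over $K$ with $j(E)\notin k$. Then for all but finitely many primes $p$,
\[E(K_S(p))=E(K).\]
\end{thm}

The behavior of ranks in towers with a fixed branch locus was studied by Silverman \cite{Sil00,Sil04}. Fastenberg \cite{Fas97} proved finite generation in the tower $\C(t^{1/n})$ under a condition on the singular fibers. Ellenberg \cite{Ell06} asked whether the rank is bounded in a tower whose Galois group is a $p$-adic Lie group. He proved finite generation for certain such towers under hypotheses on $p$ and on the Galois action on a Selmer group, and Pacheco \cite{Pac09} extended this to abelian varieties. Finite generation in abelian towers was obtained recently in the preprint \cite{MW26}.

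For all but finitely many $p$, Theorem~\ref{thm:elliptic} answers Ellenberg's question for every pro-$p$ tower unramified outside $S$, analytic or not. To our knowledge, no result of this kind was available for a general elliptic curve in a non-abelian tower.

The proof applies in higher dimension as well. Call an abelian variety over $K$ \emph{totally degenerate} if, over some finite extension of $K$, there is a place at which the identity component of the special fiber of its N\'eron model is a torus. An elliptic curve with $j(E)\notin k$ is totally degenerate, since $j(E)$ has a pole.

\begin{thm}\label{thm:main}
Let $A$ be a totally degenerate abelian variety over $K$. Then $A(K_S(p))=A(K)$ for all but finitely many primes $p$.
\end{thm}

\begin{rems}\mbox{}
\begin{enumerate}
\item Some hypothesis on $A$ is needed. If $C$ is an elliptic curve and $A=C\times_kK$, then the covers $[p^n]:C\to C$ give new points for every $p$.
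\item Any given prime can be exceptional. Indeed, one may take for $K$ the subfield of $\C(t)(E[p])$ fixed by an automorphism of order $p$. We do not know whether the rank is bounded at the exceptional primes.
\item Total degeneracy ensures, among other things, that the reduction of $A$ modulo every large prime is ordinary. Our argument does not apply at non-ordinary primes.
\end{enumerate}
\end{rems}

The next result collects some applications. Recall that a field is \emph{large} \cite{Pop96} if every smooth curve over it with one rational point has infinitely many.

\begin{thm}\label{thm:apps}
In each of the following statements, $p$ is any prime outside a finite set depending on the given data.
\begin{enumerate}
\item Given $K$, $S$, and a totally degenerate $A$, every torsor $X$ under $A$ satisfies $X(K_S(p))=X(K)$. So does every smooth projective curve of positive genus with Jacobian $A$.
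\item Given $K$ and $S$, the field $K_S(p)$ is not large.
\item Given an elliptic scheme $\EE$ with non-constant $j$-invariant over a smooth, connected, quasi-projective complex variety $V$, every section of $\EE$ over a connected Galois \'etale cover of $V$ of $p$-power degree descends to $V$.
\end{enumerate}
\end{thm}

Here is an outline of the proof. We may assume that everything is defined over a number field. A $p$-group acting on a non-zero $\F_p$-vector space fixes a non-zero vector, so points in the tower give classes in the cohomology of $A[p]$ on the base curve. These lie in a Galois module $W$ of bounded dimension. At each place above $p$, we show that all classes in $W$ extend to flat torsors, however bad the reduction of the covers may be. The classes with trivial reduction form a connected finite flat group scheme, and a comparison of weights shows that there are none. It follows that the field generated by the points of $A$ is unramified along every fiber of characteristic $p$. A second comparison of weights then shows that this field is $K$.

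Several ingredients have known sources. Controlling a pro-$p$ tower by Galois theory at its bottom layer is the strategy of \cite{Ell06}. The comparison of Raynaud's theorem with Weil's bounds follows Faltings \cite{Fal83}. The formal group in Section~\ref{s:kernel} is of the kind introduced by Artin and Mazur \cite{AMa77}. The vanishing argument in Section~\ref{s:charp} combines a construction of Artin and Milne \cite{AMi76} with positivity of the Hodge bundle, as in work of R\"ossler \cite{Ros15} and Yuan \cite{Yua21} on purely inseparable points.

\subsection{Plan of the paper}
Section~\ref{s:prelims} reduces Theorems~\ref{thm:elliptic} and \ref{thm:main} to an arithmetic statement, Theorem~\ref{thm:arith}. Section~\ref{s:stack} defines flat classes and their reductions. The reductions are studied in Section~\ref{s:charp}, and the kernel of reduction in Section~\ref{s:kernel}. Section~\ref{s:weights} contains the comparison of weights. Theorem~\ref{thm:arith} is proved in Section~\ref{s:proof}, and Theorem~\ref{thm:apps} in Section~\ref{s:apps}.

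\section{Preliminaries on Kummer classes and Hodge bundles}\label{s:prelims}
In this section we fix notation, pass to a number field, and record the positivity that will be needed.

\subsection{Kummer classes}
Put $U=C\setminus S$, and suppose that $A$ extends to an abelian scheme over $U$. A \emph{$p$-cover} is a connected, finite, \'etale Galois cover $U'\to U$ whose group is a $p$-group. We always write $K'$ for its function field. Every $Q\in A(K')$ extends to a section over $U'$, and sending $Q$ to the torsor $[n]^{-1}(Q)$ gives an injection
\[\delta:A(K')/nA(K')\into H^1(U',A[n]).\]
A totally degenerate abelian variety has no non-zero constant isogeny factor over any finite extension of $K$. For such $A$, the group $A(K')$ is therefore finitely generated \cite{LN59}.

\subsection{Arithmetic models}\label{ss:model}
Let $F$ be a number field and let $N$ be an even positive integer divisible by its discriminant. We consider the following data over $\OO_F[1/N]$:
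\begin{itemize}
\item a smooth projective curve $\CC$ with geometrically connected fibers;
\item a finite set $S$ of disjoint sections of $\CC$, and an element $s_0\in S$;
\item a semiabelian scheme $\cA\to\CC$ of relative dimension $g\ge1$ that is abelian away from $S$, an extension of an abelian scheme by a torus along each $s\in S$, and a torus along $s_0$.
\end{itemize}
We write $U$ for the complement of $S$, and we indicate base change by subscripts. Put $K=\Qbar(\CC)$ and $A=\cA_K$.

\begin{thm}\label{thm:arith}
With data as in Section~\ref{ss:model}, if $p$ is sufficiently large, then $A(K')=A(K)$ for every $p$-cover of $U_{\Qbar}$.
\end{thm}

\subsection{Proof that Theorem~\ref{thm:arith} implies Theorems~\ref{thm:elliptic} and \ref{thm:main}}
It suffices to treat Theorem~\ref{thm:main}. We may enlarge $S$. We may also replace $K$ by a finite extension $K_1$ and $S$ by its preimage $S_1$. Indeed, $K_S(p)\subset(K_1)_{S_1}(p)$, and $K_S(p)\cap K_1=K$ when $p\nmid[K_1:K]$. So we assume that $A$ is the generic fiber of a semiabelian scheme over $C$ that is abelian over $U$ and has a toric fiber.

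These data spread out, with the same properties, over a finitely generated $\Qbar$-subalgebra $B\subset k$. Extend a $\Qbar$-algebra homomorphism $B\to\Qbar$ to a place of $k$. This gives a strictly henselian valuation ring $\Lambda\supset B$ with fraction field $k$ and residue field $\Qbar$. By the specialization theorem for tame covers \cite[Exp.~XIII]{SGA1}, finite \'etale covers of $U_\Lambda$, of $U_k$, and of $U_{\Qbar}$ form equivalent categories.

Let $U'$ be a $p$-cover of $U_k$, extended over $\Lambda$. Reduction at the generic point of the special fiber gives a Galois equivariant homomorphism from $A(K')$ to the corresponding group over $\Qbar$. Suppose that $Q$ reduces to zero. For every $n$, the extension of the torsor $[n]^{-1}(Q)$ to $U'_\Lambda$ is then trivial on the special fiber, and so is trivial. Thus $Q\in\bigcap_nnA(K')=0$, and reduction is injective.

The special fiber has a model as in Section~\ref{ss:model}, independent of $p$ and $U'$. By Theorem~\ref{thm:arith}, the group of $U'$ acts trivially on $A(K')$ once $p$ is large. \qed

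\subsection{The Hodge bundle}
From here through Section~\ref{s:proof}, we work with the data of Section~\ref{ss:model}. Let $\omega$ be the pull-back of $\Omega^1_{\cA/\CC}$ along the zero section. For $s\in S$, the local monodromy $\gamma_s$ on the integral homology of a complex fiber satisfies $(\gamma_s-1)^2=0$, and $\gamma_{s_0}-1$ has rank $g$. We write $\F=\overline{\F}_p$, and $\varphi$ for the absolute Frobenius.

\begin{lemma}\label{lemma:hodge}
If $p$ is sufficiently large, then on every geometric fiber $\CC_\F$ we have
\[\Hom(\omega,\OO)=0\qquad\text{and}\qquad\Hom(\varphi^*\omega,\Omega^1(S))=0.\]
\end{lemma}

\begin{proof}
Over $\C$, the Hodge bundle is the sum of an ample bundle and a flat bundle, and the latter comes from a unitary direct summand of the variation of Hodge structure \cite{Kol87,VZ04}. On this summand $\gamma_{s_0}$ is unipotent and unitary, hence trivial. But the kernel and the image of $\gamma_{s_0}-1$ coincide, so it cannot vanish on a non-zero direct summand. Thus $\omega$ is ample in characteristic zero.

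Choose $n$ such that $\OO(n)\otimes\OO_\CC(-s_0)$ is ample on the generic fiber of $\mathbb{P}(\omega)$. It is then ample on all fibers of large characteristic. On such a fiber, every line bundle quotient of $\omega$ has degree greater than $1/n$, and every line bundle quotient of $\varphi^*\omega$ has degree greater than $p/n$. Both assertions follow when $p>n\deg\Omega^1(S)$.
\end{proof}

\subsection{Assumptions on $p$}\label{ss:p}
We assume from now on that $p\nmid N$, that $A(K)[p]=0$, that $\gamma_{s_0}-1$ has rank $g$ modulo $p$, and that the conclusion of Lemma~\ref{lemma:hodge} holds. This excludes finitely many primes.

If $U'$ is a $p$-cover with group $\Gamma$, then $A(K')[p]$ has no non-zero $\Gamma$-invariants, and so it is zero. Inflation and restriction then give
\begin{equation}\label{eq:infres}
H^1(U_{\Qbar},A[p])\cong H^1(U',A[p])^\Gamma.
\end{equation}

\section{Flat torsors on a root stack}\label{s:stack}
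In this section and the next two, we fix a place $v$ of $F$ above $p$. Let $O=W(\F)$, let $L_0$ be its fraction field, and choose an embedding $\Qbar\into\overline{L}_0$ inducing $v$. The group $I_v=\Gal(\overline{L}_0/L_0)$ maps onto an inertia group at $v$. The letter $L$ denotes a finite extension of $L_0$, with ring of integers $O_L$ and maximal ideal $\m$.

Put $\kappa=\F(\CC)$. The \emph{Gauss point} is the generic point of the special fiber of $\CC_{O_L}$. Its local ring is a discrete valuation ring with residue field $\kappa$. Torsors are taken in the fppf topology.

\subsection{The root stack}\label{ss:root}
Let $\pi:\XX\to\CC_O$ be the stack of $p$-th roots of the divisor $S$. It is isomorphic to $U_O$ over $U_O$. Over an affine open set $V$ on which $S$ is cut out by an \'etale coordinate $z$, it is the quotient by $\mu_p$ of the chart
\[\spec\OO(V)[w]/(w^p-z).\]
These charts are smooth curves over $O$. We use four facts.
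\begin{enumerate}
\item The functor $\pi_*$ is exact on quasi-coherent sheaves and commutes with base change. After any base change, a morphism from $\pi^{-1}(V)$ to a scheme factors uniquely through $V$. This holds because $\mu_p$ is linearly reductive; see \cite{AOV08}.
\item If $T$ is finite over $\XX_{O_L}$ or over $\XX_\F$, then any section over the generic point extends uniquely to a global section. This holds because the charts are normal.
\item Finite locally free group schemes, and torsors under them, extend uniquely across a finite set of closed points of $\XX_{O_L}$. Indeed, the charts are regular of dimension two, so removing these points does not change the tensor category of vector bundles.
\item If $T$ is finite locally free over $\XX_{O_L}$ and has compatible sections modulo all $\m^n$, then it has a section. To see this, write $T=\spec\mathcal{B}$, and apply the theorem on formal functions to $\pi_*\mathcal{B}^\vee$ using (1).
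\end{enumerate}

A finite \'etale cover of $U_L$ extends to a finite \'etale cover of $\XX_L$ if its local monodromies have order dividing $p$. This applies to $A[p]$ and to every torsor under $A[p]$ or $\Z/p$. Indeed, the local monodromy of such a torsor is given by a matrix $\gamma$ over $\F_p$ with $(\gamma-1)^3=0$, and $p\ge3$.

In particular, $A[p]$ extends over $U_O\cup\XX_{L_0}$. By (3), it extends to a finite locally free commutative group scheme $G$ over $\XX$.

\begin{lemma}\label{lemma:G}
The pull-back of $\cA[p]$ to $\XX$ is an open subgroup of $G$. The abelian variety $\cA_\kappa$ is ordinary, and $G(\kappa)=0$.
\end{lemma}

\begin{proof}
Let $R=O[[z]]$ be the completion along a section $s\in S$. We recall the uniformization of $\cA_R$ from \cite[Ch.~III, \S\S5 and 7]{FC90}. There are a lattice $Y$, an extension $\tilde A$ of an abelian scheme over $R$ by a split torus $D$, and a homomorphism $\iota:Y\to\tilde A(R[1/z])$ whose projection to the abelian scheme extends over $R$. Over $R[1/z]$, the group $\cA[p]$ is the $p$-torsion of this 1-motive, namely the sheaf
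\[\{(y,a)\in Y\times\tilde A:pa=\iota(y)\}\,\big/\,\{(py,\iota(y)):y\in Y\}.\]
Its subgroup $\tilde A[p]$ is the finite part of $\cA[p]_R$. (The identification is made in \cite{FC90} over the fraction field, compatibly for all powers of $p$. It extends to $R[1/z]$ by Tate's full faithfulness theorem \cite[Thm.~4]{Tat67}.)

Since $R[1/z]^\times=R^\times\times z^\Z$, we may write $\iota(y)=\iota_0(y)+\nu(y)(z)$, with homomorphisms $\iota_0:Y\to\tilde A(R)$ and $\nu:Y\to X_*(D)$. Let $w^p=z$. Over $O[[w]][1/w]$, the map $(y,a)\mapsto(y,a-\nu(y)(w))$ identifies the $p$-torsion for $\iota$ with the $p$-torsion for $\iota_0$. The latter is finite locally free over $O[[w]]$, so it is the pull-back of $G$. It contains $\tilde A[p]$ as an open subgroup.

The identity over $U_O$ extends to a homomorphism $\cA[p]_\XX\to G$. It extends over $\XX_{L_0}$ by normality, and across the remaining closed points because $\cA[p]_\XX$ is Cohen--Macaulay and $G$ is affine over $\XX$. The local description shows that this homomorphism is \'etale. Its kernel is \'etale, separated, and generically trivial, so it is an open immersion.

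Now take $s=s_0$, so that $\tilde A=D$. Over $\F((z))$, the group $\cA[p]$ contains $D[p]\cong\mu_p^g$, so $\cA_\kappa$ is ordinary. The map $\nu$ is bijective modulo $p$, because it computes $\gamma_{s_0}-1$ on $A[p]$. A point of $\cA[p]$ over $\F((z))$ lying above $y\in Y/pY$ gives a $p$-th root of $\iota(y)$. Then $\nu(y)\equiv0\pmod p$, and so $y=0$. As $\mu_p(\F((z)))$ is trivial, the point is zero.
\end{proof}

\subsection{Flat classes}\label{ss:flat}
Let $H$ be either $G$ or $\Z/p$. We call a class
\[c\in H^1(U_{\Qbar},H)=H^1(U_{\overline{L}_0},H)\]
\emph{flat} (at $v$) if it comes from an $H$-torsor $T_c$ over $\XX_{O_L}$ for some $L$. By \ref{ss:root}(2), two such torsors become isomorphic after enlarging $L$. The flat classes form an $I_v$-stable subgroup, and restriction to the special fiber defines a homomorphism
\[r_v:\{\text{flat classes}\}\to H^1(\XX_\F,H).\]
Since $I_v$ acts trivially on $\F$, we have
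\begin{equation}\label{eq:inv}
r_v(\tau c)=r_v(c)\qquad\text{for }\tau\in I_v.
\end{equation}

\begin{lemma}\label{lemma:criterion}
If an $H$-torsor over $U_L$ extends over the strict henselization at the Gauss point, then it extends over $\XX_{O_L}$.
\end{lemma}

\begin{proof}
Over a normal base, an isomorphism between the generic fibers of two $H$-torsors extends uniquely. Hence the given extension descends to the local ring at the Gauss point, and it spreads out to a neighborhood. The torsor also extends over $\XX_L$. Only finitely many closed points remain, and \ref{ss:root}(3) applies.
\end{proof}

\begin{lemma}\label{lemma:Zp}
Let $T$ be a $\Z/p$-torsor over $U_L$ that is \'etale at the Gauss point. Then its class in $H^1(U_{\Qbar},\Z/p)$ is fixed by $I_v$. If $T$ is split at the Gauss point, then its class is zero.
\end{lemma}

\begin{proof}
The class is flat by Lemma~\ref{lemma:criterion}. A section of an \'etale torsor over $\XX_\F$ lifts uniquely modulo each $\m^n$, so \ref{ss:root}(4) shows that $r_v$ is injective for $H=\Z/p$. The first assertion now follows from \eqref{eq:inv}, and the second from \ref{ss:root}(2).
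\end{proof}

\section{Torsors in characteristic $p$}\label{s:charp}
In this section we work over $\XX_\F$. Let $G'$ be the pull-back of the kernel of Frobenius on $\cA$. By Lemma~\ref{lemma:G}, it is a finite locally free subgroup of $G$, and the quotient $G''=G/G'$ is \'etale over $\kappa$.

\begin{lemma}\label{lemma:frob}
We have $H^1(\XX_\F,G')=0$.
\end{lemma}

\begin{proof}
Let $T$ be a $G'$-torsor, and let $V\to\XX_\F$ be a morphism from a smooth $\F$-scheme. Frobenius kills $G'$, so the relative Frobenius $T_V\to\varphi^*T_V$ factors through a section of $\varphi^*T_V$. This is a morphism $\sigma:V\to T_V$ lying over $\varphi$. Since $d\varphi=0$, its differential gives a map
\[\theta_V:\varphi^*\omega=\sigma^*\Omega^1_{T_V/V}\to\Omega^1_V,\]
which is functorial in $V$. If $\theta_V=0$, then $\sigma^*$ takes functions to $p$-th powers, and $T_V$ has a section.

We claim that $\theta=\theta_{U_\F}$ has at most simple poles along $S$. Near a point of $S$, write $\theta=h\,dz/z$, with $h$ a rational section of $\varphi^*\omega^\vee$. Let $V$ be the surface obtained from a neighborhood of this point by adjoining $w$ and $u^{\pm1}$ subject to $z=uw^p$. It is smooth, it maps to $\XX_\F$, and it is faithfully flat over the neighborhood. The form $\theta_V=h\,du/u$ is regular, so $h$ is regular. This proves the claim.

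Lemma~\ref{lemma:hodge} now gives $\theta=0$. Thus $T$ has a section over $U_\F$, and it is trivial by \ref{ss:root}(2).
\end{proof}

\begin{prop}\label{prop:charp}
Let $\kappa'/\kappa$ be a finite normal extension, not necessarily separable, whose automorphism group is a $p$-group.
\begin{enumerate}
\item We have $G''(\kappa')=0$ and $\cA(\kappa')[p]=0$.
\item A $G$-torsor over $\XX_\F$ that has a point over $\kappa'$ is trivial.
\end{enumerate}
\end{prop}

\begin{proof}
In the exact sequence
\[G(\XX_\F)\to G''(\XX_\F)\to H^1(\XX_\F,G'),\]
the outer groups vanish by Lemmas~\ref{lemma:G} and \ref{lemma:frob}. By \ref{ss:root}(2), it follows that $G''(\kappa)=0$. As $G''_\kappa$ is \'etale, the $p$-group $\Aut(\kappa'/\kappa)$ has no non-zero invariants in $G''(\kappa')$. Hence $G''(\kappa')=0$. Since also $G'(\kappa')=0$, this proves (1).

Let $T$ be a torsor as in (2). By (1), the $G''$-torsor $T/G'$ has exactly one point over $\kappa'$. This point is invariant, and $T/G'$ is \'etale over $\kappa$, so the point is $\kappa$-rational. By \ref{ss:root}(2), $T/G'$ is trivial. Therefore $T$ comes from a $G'$-torsor, and Lemma~\ref{lemma:frob} shows that it is trivial.
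\end{proof}

\section{The kernel of reduction}\label{s:kernel}
We next describe the action of inertia on flat classes with trivial reduction. Write $\chi$ for the cyclotomic character modulo $p$.

\subsection{A formal group}
For an Artinian local $O$-algebra $R$ with residue field $\F$, let $\hat\cA_R$ be the Zariski sheaf on $\CC_\F$ of sections of $\cA$ over $\CC_R$ that vanish on $\CC_\F$. Put
\[\Phi(R)=H^1(\CC_\F,\hat\cA_R).\]
Since $\cA$ is smooth, $\hat\cA_R$ is an iterated extension of copies of $\omega^\vee$. Lemma~\ref{lemma:hodge} therefore gives
\begin{equation}\label{eq:H0}
H^0(\CC_\F,\hat\cA_R)=0.
\end{equation}
If $R_1\to R_0$ is surjective and $R_2\to R_0$ is arbitrary, then the sequence
\[0\to\hat\cA_{R_1\times_{R_0}R_2}\to\hat\cA_{R_1}\oplus\hat\cA_{R_2}\to\hat\cA_{R_0}\to0\]
is exact. By \eqref{eq:H0}, $\Phi$ commutes with such fiber products. Its tangent space $H^1(\CC_\F,\omega^\vee)$ has finite dimension. Schlessinger's criterion \cite[Thm.~2.11]{Sch68} shows that the group functor $\Phi$ is pro-represented by a complete Noetherian local $O$-algebra.

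\begin{prop}\label{prop:kernel}
Let $W^0\subset H^1(U_{\Qbar},A[p])$ be a non-zero $I_v$-stable subspace consisting of flat classes killed by $r_v$. Then $I_v$ acts on $\det W^0$ by $\chi^m$, for an integer $m$ with $1\le m\le\dim W^0$.
\end{prop}

\begin{proof}
Choose a Galois extension $L/L_0$ such that every $c\in W^0$ comes from a torsor $T_c$ over $\XX_{O_L}$. We first construct an equivariant injective homomorphism
\begin{equation}\label{eq:embed}
W^0\to\Phi(O_L):=\varprojlim_n\Phi(O_L/\m^n).
\end{equation}

The torsor $T_c$ has a section $\sigma_0$ over $\XX_\F$, which is unique because $G(\kappa)=0$. Let $R=O_L/\m^n$. Since $\cA[p]$ is open in $G$, the orbit $\cA[p]\cdot\sigma_0$ is the special fiber of an open substack $T'\subset(T_c)_R$, and $T'$ is an $\cA[p]$-torsor over $\XX_R$. Let $P$ be the induced $\cA$-torsor. Multiplication by $p$ induces a map $\rho:P\to\cA$ with $\rho^{-1}(0)=T'$.

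The torsor $P$ is smooth. By \ref{ss:root}(1), the section $\sigma_0$ lifts to $P$ over the preimage of each affine open subset of $\CC_R$, and the differences between these lifts form a cocycle in $\hat\cA_R$. Its class in $\Phi(R)$ does not depend on the choices. It is additive in $c$, and it is compatible with $n$ and with $\Gal(L/L_0)$. This defines \eqref{eq:embed}.

Suppose that $c$ maps to zero. For each $n$, the section $\sigma_0$ then lifts to a global section $\sigma_n$ of $P$. By \eqref{eq:H0}, this lift is unique and $\rho(\sigma_n)=0$. Thus the $\sigma_n$ are compatible sections of $T_c$, and $c=0$ by \ref{ss:root}(4).

Now consider the schematic closure of $W^0$ in $\Phi$. Its coordinate ring is the image of the coordinate ring of $\Phi$ in $\prod_{c\in W^0}O_L$. This ring is finite and flat over $O$, and it is local. Since $W^0$ is a Galois stable subgroup, the closure is a connected finite flat group scheme over $O$ with generic fiber $W^0$.

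We apply two results of Raynaud for the absolutely unramified ring $O$. By \cite[Cor.~3.4.4]{Ray74}, inertia acts on a Jordan--H\"older factor of $W^0$ of dimension $d$ through $\psi_1^{n_1}\cdots\psi_d^{n_d}$, where the $\psi_i$ are the fundamental characters of level $d$ and $n_i\in\{0,1\}$. The determinant of this factor is $\chi^{n_1+\cdots+n_d}$. Let $m$ be the sum of the $n_i$ over all factors. Then $0\le m\le\dim W^0$, and $I_v$ acts on $\det W^0$ by $\chi^m$.

If $m=0$, then $W^0$ contains a line with trivial action. Since $p>2$, a commutative finite flat group scheme over $O$ killed by $p$ is determined by its generic fiber \cite[Thm.~3.3.3]{Ray74}. The closure of this line is therefore $\Z/p$, which contradicts connectedness.
\end{proof}

\section{Interlude on determinants and weights}\label{s:weights}
This section contains the global input. Consider the $\Gal(\Qbar/F)$-modules
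\[H_p=H^1(U_{\Qbar},A[p])\qquad\text{and}\qquad H'_p=H^1(U_{\Qbar},\Z/p).\]
Their dimensions are bounded independently of $p$. Since $U_{\Qbar}$ is affine and $A(K)[p]=0$, they are the reductions of the torsion-free modules $H^1(U_{\Qbar},T_pA)$ and $H^1(U_{\Qbar},\Z_p)$. We need two further properties.

First, they are unramified outside $pN$. Moreover, at each place dividing $N$, an open subgroup of inertia that is independent of $p$ acts unipotently. The latter statement holds for the $p$-adic cohomology of any fixed smooth variety, by de Jong's theorem \cite[Prop.~6.3.2]{Ber97}. It applies here because $H^1(U_{\Qbar},V_pA)$ is a subquotient of $H^2(-,\Q_p(1))$ of the dual abelian scheme over $U_{\Qbar}$.

Second, fix a place $\lambda\nmid N$. For $p$ prime to $\lambda$, the characteristic polynomials of Frobenius at $\lambda$ on the two $p$-adic cohomology groups have rational coefficients and do not depend on $p$. For $V_pA$, this follows from duality and the trace formula, as $H^0$ and $H^2$ vanish. The sheaves $V_pA$ and $\Q_p$ are pure of weights $-1$ and $0$, so their first cohomology groups have weights $\ge0$ and $\ge1$ respectively \cite[3.3.5]{Del80}. Hence the eigenvalues of \emph{arithmetic} Frobenius have complex absolute values $\le1$ in the first case, and $<1$ in the second.

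\begin{lemma}\label{lemma:weights}
The following hold for all sufficiently large $p$.
\begin{enumerate}
\item Let $W\subset H_p$ be a Galois submodule. Suppose that for each $v\mid p$, the group $I_v$ acts on $\det W$ by $\chi^{m_v}$, with $0\le m_v\le\dim W$. Then every $m_v$ is zero.
\item If a Galois submodule $W\subset H'_p$ is unramified at every $v\mid p$, then $W=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (2), put $m_v=0$. Let $\psi$ be the determinant of $\Ind_F^\Q W$, and let $m=\sum_{v\mid p}[F_v:\Q_p]m_v$. The integer $m$ is bounded independently of $p$. Since $p$ is unramified in $F$, the character $\psi\chi^{-m}$ is unramified at $p$. By the first property above, there is an integer $e\ge1$, independent of $p$ and $W$, such that $(\psi\chi^{-m})^e$ is unramified at every finite prime. This character of $\Gal(\Qbar/\Q)$ is then trivial.

Fix a prime $\ell\nmid N$ that splits completely in $F$, and take $p\ne\ell$. Evaluation at an arithmetic Frobenius at $\ell$ gives
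\[\ell^{me}\equiv\beta^e\]
modulo a prime above $p$. Here $\beta$ is a product of $[F:\Q]\dim W$ of the Frobenius eigenvalues at places above $\ell$. The pair $(m,\beta)$ lies in a finite set independent of $p$, so for large $p$ the congruence is an equality. As $|\beta|\le1$, we get $m=0$ and $|\beta|=1$. This proves (1). In case (2), every factor of $\beta$ has absolute value $<1$, so the product is empty and $W=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:arith}}\label{s:proof}
Let $p$ satisfy the assumptions of Section~\ref{ss:p} and the conclusion of Lemma~\ref{lemma:weights}. Define
\[W=\left\{c\in H_p\ :\ c|_{U'}\in\delta(A(K'))\text{ for some $p$-cover }U'\right\}.\]
This is a subspace of $H_p$. It is stable under $\Gal(\Qbar/F)$, because conjugates of $p$-covers are $p$-covers.

\begin{prop}\label{prop:flat}
Every class in $W$ is flat at every $v\mid p$.
\end{prop}

\begin{proof}
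Suppose that $c|_{U'}=\delta(Q)$. Choose $L$ so that $U'$ and its Galois action, the point $Q$, a torsor $T$ representing $c$, and an isomorphism $T|_{U'}\cong[p]^{-1}(Q)$ are all defined over $L$. Let $M$ be the fraction field of the henselization at the Gauss point, and let $M'/M$ be the Galois $p$-extension defined by $U'$. Write $\Pi'\subset\Pi$ for the absolute Galois groups of $M'$ and $M$, and $J\subset\Pi$ for the inertia group.

Over the henselization, $\cA[p]$ has a connected--\'etale sequence. Let $\Delta$ be the unramified $\Pi$-module given by the \'etale quotient. By Proposition~\ref{prop:charp}(1), we have $\Delta^{\Pi'}=0$. The image of $[T]$ in $H^1(M,\Delta)$ restricts to a $\Pi$-equivariant homomorphism $f:J\to\Delta$.

The point $Q$ extends over the valuation ring of $M'$, and so does the torsor $[p]^{-1}(Q)$. Its quotient by the connected part of $\cA[p]$ is \'etale, so $f$ vanishes on $J\cap\Pi'$. Both $J$ and $\Pi'$ are normal in $\Pi$. For $\sigma\in\Pi'$ and $\tau\in J$, the commutator of $\sigma$ and $\tau$ therefore lies in $J\cap\Pi'$, and
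\[\sigma f(\tau)=f(\sigma\tau\sigma^{-1})=f(\tau).\]
Thus $f$ takes values in $\Delta^{\Pi'}=0$.

Over the strict henselization, the connected part of $\cA[p]$ is isomorphic to $\mu_p^g$, since $\cA_\kappa$ is ordinary. As $f=0$, the torsor $T$ over $M^{\mathrm{sh}}$ is induced by a Kummer torsor attached to some $a_1,\dots,a_g\in(M^{\mathrm{sh}})^\times$. A uniformizer of $L$ is a uniformizer of $M^{\mathrm{sh}}$. After adjoining a $p$-th root of it to $L$, we may take the $a_i$ to be units. The torsor then extends over the strict henselization, and Lemma~\ref{lemma:criterion} shows that $c$ is flat.
\end{proof}

\begin{prop}\label{prop:injective}
For every $v\mid p$, the map $r_v$ is injective on $W$.
\end{prop}

\begin{proof}
Let $W_v^0$ be its kernel. By \eqref{eq:inv}, this subspace is $I_v$-stable, and $I_v$ acts trivially on $W/W_v^0$. By Proposition~\ref{prop:kernel}, $I_v$ acts on $\det W$ by $\chi^{m_v}$, where $0\le m_v\le\dim W$, and $m_v>0$ if $W_v^0\ne0$. Lemma~\ref{lemma:weights}(1) shows that every $m_v$ is zero.
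\end{proof}

We now return from cohomology classes to points. Let $U'$ be a $p$-cover with group $\Gamma$, and fix $v\mid p$. Choose $L$ so that $U'$, the action of $\Gamma$, and the finitely generated group $A(K')$ are defined over $L$, and so that every $c\in W$ comes from a torsor $T_c$ over $\XX_{O_L}$.

\begin{prop}\label{prop:inertia}
There is a unique place of $L(U')$ above the Gauss point, and its inertia group acts trivially on $A(K')$.
\end{prop}

\begin{proof}
A proper subgroup of $\Gamma$ is contained in a normal subgroup of index $p$. If a decomposition group were proper, we would obtain a geometrically connected $\Z/p$-cover of $U_L$ split at the Gauss point. This contradicts Lemma~\ref{lemma:Zp}, so the place is unique.

Its residue field $\kappa'$ is normal over $\kappa$, and $\Aut(\kappa'/\kappa)$ is a quotient of $\Gamma$. Let $Z$ be the kernel of the $\Gamma$-equivariant reduction map
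\[A(K')\to\cA(\kappa').\]
The inertia group acts trivially on the target, so it suffices to show that $Z=0$.

By Proposition~\ref{prop:charp}(1), the group $A(K')/Z$ has no $p$-torsion. Hence $Z/pZ$ injects into $A(K')/pA(K')$. Suppose that $Z/pZ\ne0$. Since $\Gamma$ is a $p$-group, there is a $Q\in Z$ whose class in $Z/pZ$ is non-zero and invariant. By \eqref{eq:infres}, $\delta(Q)$ is the restriction of a non-zero class $c\in W$.

The geometric isomorphism $T_c|_{U'}\cong[p]^{-1}(Q)$ is unique because $A(K')[p]=0$, so it is defined over $L$. By normality, it extends over the valuation ring of our place. As $Q$ reduces to zero, the special fiber of $T_c$ has a point over $\kappa'$. Proposition~\ref{prop:charp}(2) gives $r_v(c)=0$, contradicting Proposition~\ref{prop:injective}.

Thus $Z=pZ$, and the finitely generated group $Z$ is finite of order prime to $p$. Reduction is injective on torsion of order prime to $p$, so $Z=0$.
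\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
Let
\[W'\subset H'_p=\Hom(\pi_1(U_{\Qbar}),\Z/p)\]
be the set of characters that factor through the image of $\pi_1(U_{\Qbar})$ in $\Aut(A(K'))$ for some $p$-cover $U'$. This is a $\Gal(\Qbar/F)$-stable subspace.

Let $v\mid p$. By Proposition~\ref{prop:inertia}, every element of $W'$ is represented, for a suitable $L$, by a torsor over $U_L$ that is \'etale at the Gauss point. By Lemma~\ref{lemma:Zp}, $W'$ is unramified at $v$. Lemma~\ref{lemma:weights}(2) now gives $W'=0$.

For any $p$-cover, the image of $\pi_1(U_{\Qbar})$ in $\Aut(A(K'))$ is therefore a finite $p$-group with no quotient of order $p$. Such a group is trivial, and so $A(K')=A(K)$.
\end{proof}

\section{Applications to rational points}\label{s:apps}
We conclude by deducing the three statements of Theorem~\ref{thm:apps}.

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
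For (1), take $p$ such that $A(K_S(p))=A(K)$ and $A(K)[p]=0$. Let $X$ be a torsor under $A$, and let $x\in X(K')$, where $K'\subset K_S(p)$ is finite and Galois over $K$. The cocycle $\sigma\mapsto\sigma x-x$ takes values in $A(K')=A(K)$. It is thus a homomorphism from a $p$-group to a group without $p$-torsion, and it vanishes. Hence $x\in X(K)$. A curve of positive genus embeds in the torsor $\mathrm{Pic}^1$ under its Jacobian, which gives the second assertion.

For (2), choose a non-constant $t\in K$, and let $X$ be the curve of genus two given by
\[y^2=(x^2-t)((x-1)^2-t)((x-2)^2-t).\]
Its points at infinity are rational. At a zero of $t$, it degenerates to two rational curves meeting in three nodes. Thus $X$ is not isotrivial, and its Jacobian is totally degenerate. The set $X(K)$ is finite by the theorem of Manin and Grauert \cite{Gra65}. By (1), $X(K_S(p))$ is finite and non-empty for almost all $p$.

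For (3), the Lefschetz theorem for quasi-projective varieties \cite[Part~II, \S5.1]{GM88} provides a smooth connected curve $B\subset V$ on which $j$ is non-constant and for which $\pi_1(B)\to\pi_1(V)$ is surjective. Take $p$ such that Theorem~\ref{thm:elliptic} holds for $\EE|_B$, with $S$ the set of points at infinity of $B$. Let $V'\to V$ be a cover as in the statement. The preimage $B'$ of $B$ is a $p$-cover with the same group, and $\pi_1(B')\to\pi_1(V')$ is surjective.

Let $Q\in\EE(V')$ and $\sigma\in\Gal(V'/V)$. Then $\sigma Q-Q$ vanishes on $B'$. The maps $H^1(V',\EE[n])\to H^1(B',\EE[n])$ are injective, so $\sigma Q-Q$ is divisible by every $n$ in $\EE(V')$. This group is finitely generated \cite{LN59}. Therefore $\sigma Q=Q$, and $Q$ descends to $V$.
\end{proof}

\begin{thebibliography}{AMa77}

\bibitem[AMa77]{AMa77}
M.~Artin and B.~Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 87--131.

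\bibitem[AMi76]{AMi76}
M.~Artin and J.~S. Milne, \emph{Duality in the flat cohomology of curves}, Invent. Math. \textbf{35} (1976), 111--129.

\bibitem[AOV08]{AOV08}
D.~Abramovich, M.~Olsson, and A.~Vistoli, \emph{Tame stacks in positive characteristic}, Ann. Inst. Fourier \textbf{58} (2008), 1057--1091.

\bibitem[Ber97]{Ber97}
P.~Berthelot, \emph{Alt\'erations de vari\'et\'es alg\'ebriques (d'apr\`es A. J. de Jong)}, Ast\'erisque \textbf{241} (1997), 273--311.

\bibitem[Del80]{Del80}
P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[Ell06]{Ell06}
J.~S. Ellenberg, \emph{Selmer groups and Mordell--Weil groups of elliptic curves over towers of function fields}, Compos. Math. \textbf{142} (2006), 1215--1230.

\bibitem[Fal83]{Fal83}
G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

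\bibitem[Fas97]{Fas97}
L.~A. Fastenberg, \emph{Mordell--Weil groups in procyclic extensions of a function field}, Duke Math. J. \textbf{89} (1997), 217--224.

\bibitem[FC90]{FC90}
G.~Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer-Verlag, Berlin, 1990.

\bibitem[GM88]{GM88}
M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer-Verlag, Berlin, 1988.

\bibitem[Gra65]{Gra65}
H.~Grauert, \emph{Mordells Vermutung \"uber rationale Punkte auf algebraischen Kurven und Funktionenk\"orper}, Publ. Math. IH\'ES \textbf{25} (1965), 131--149.

\bibitem[Kol87]{Kol87}
J.~Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, Algebraic geometry, Sendai, 1985, Adv. Stud. Pure Math. \textbf{10} (1987), 361--398.

\bibitem[LN59]{LN59}
S.~Lang and A.~N\'eron, \emph{Rational points of abelian varieties over function fields}, Amer. J. Math. \textbf{81} (1959), 95--118.

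\bibitem[MW26]{MW26}
\emph{Mordell--Weil groups over unramified abelian extensions of function fields}, preprint (2026), arXiv:2612.22835.

\bibitem[Pac09]{Pac09}
A.~Pacheco, \emph{Selmer groups of abelian varieties in extensions of function fields}, Math. Z. \textbf{261} (2009), 787--804.

\bibitem[Pop96]{Pop96}
F.~Pop, \emph{Embedding problems over large fields}, Ann. of Math. (2) \textbf{144} (1996), 1--34.

\bibitem[Ray74]{Ray74}
M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France \textbf{102} (1974), 241--280.

\bibitem[R\"os15]{Ros15}
D.~R\"ossler, \emph{On the group of purely inseparable points of an abelian variety defined over a function field of positive characteristic}, Comment. Math. Helv. \textbf{90} (2015), 23--32.

\bibitem[Sch68]{Sch68}
M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. \textbf{130} (1968), 208--222.

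\bibitem[SGA1]{SGA1}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math., vol.~224, Springer-Verlag, Berlin, 1971.

\bibitem[Sil00]{Sil00}
J.~H. Silverman, \emph{A bound for the Mordell--Weil rank of an elliptic surface after a cyclic base extension}, J. Algebraic Geom. \textbf{9} (2000), 301--308.

\bibitem[Sil04]{Sil04}
J.~H. Silverman, \emph{The rank of elliptic surfaces in unramified abelian towers}, J. Reine Angew. Math. \textbf{577} (2004), 153--169.

\bibitem[Tat67]{Tat67}
J.~T. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, Berlin, 1967, 158--183.

\bibitem[VZ04]{VZ04}
E.~Viehweg and K.~Zuo, \emph{A characterization of certain Shimura curves in the moduli stack of abelian varieties}, J. Differential Geom. \textbf{66} (2004), 233--287.

\bibitem[Yua21]{Yua21}
X.~Yuan, \emph{Positivity of Hodge bundles of abelian varieties over some function fields}, Compos. Math. \textbf{157} (2021); arXiv:1808.03960.

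\end{thebibliography}
\end{document}
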